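\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Qgr}{Q_{\mathrm{gr}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\plov}{plov}

\title{Free subalgebras and growth of birationally commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $A$ be a finitely generated connected graded domain which is birationally commutative, or more generally birationally PI. We prove that either $A$ contains a free algebra on two homogeneous elements, or its Gelfand--Kirillov dimension is at most $d^2+1$, where $d$ is the transcendence degree of its function field. This bound is optimal. We also identify the Gelfand--Kirillov dimension with one plus the volume growth exponent of a birational map, so that it only depends on the graded quotient ring of $A$. The main geometric ingredient is derived from the Hodge index theorem: the $n$-th iterated graph of a birational map of dynamical degree $1$ in dimension $d$ has volume $O(n^{d^2})$.
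\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $\kk$ be an algebraically closed field of any characteristic, and let $A=\kk\oplus A_1\oplus A_2\oplus\cdots$ be a finitely generated graded domain with $A\neq\kk$. We say that $A$ is \emph{birationally commutative} if it is a graded subalgebra of a skew polynomial ring $K[t;\sigma]$, where $K$ is a field, $\sigma$ is a $\kk$-automorphism of $K$, and $ta=\sigma(a)t$. We say that $A$ is \emph{birationally PI} if the same holds with $K$ replaced by a division algebra of finite dimension over its center. The basic examples are the twisted homogeneous coordinate rings of Artin and Van den Bergh~\cite{AV}, and all graded domains of quadratic growth are of this kind by a theorem of Artin and Stafford~\cite{AS}. The growth of $A$ is measured by its Gelfand--Kirillov dimension
\[
\GK A=\limsup_{n\to\infty}\frac{\log\left(\dim A_0+\cdots+\dim A_n\right)}{\log n}.
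\]

A \emph{free pair} in $A$ consists of two homogeneous elements of the same degree that freely generate a free algebra. A free pair forces exponential growth, and it is a classical problem to decide for which graded algebras the converse holds, see~\cite{BG} and the references therein. Graded domains may also have intermediate growth~\cite{MSmith}.

For birationally commutative algebras, these questions are tied to the dynamics of the birational map induced by $\sigma$. When this map is an automorphism of a projective variety, the growth of the twisted homogeneous coordinate rings was described by Keeler~\cite{Keeler}. In dimension two, Rogalski~\cite{Rogalski} showed that the growth is either exponential or of dimension $3$, $4$ or $5$. S.~P.~Smith~\cite{Smith1,Smith2} constructed free pairs from automorphisms of positive entropy of projective surfaces, of the affine plane and of the two-dimensional torus. Free subalgebras of the full quotient division ring obey different rules, since they already occur when $A$ has polynomial growth~\cite{BR}.

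Our first result gives the complete alternative in every dimension. Recall that a graded Ore domain has a graded quotient ring $\Qgr(A)=D[t^{\pm1};\sigma]$, where $D$ is a division algebra. We call the center of $D$ the \emph{function field} of $A$.

\begin{thmi}\label{thm:alternative}
Let $A$ be a finitely generated connected graded domain which is birationally PI. Then exactly one of the following holds.
\begin{enumerate}
\item The algebra $A$ contains a free pair.
\item The algebra $A$ is an Ore domain, its function field is finitely generated over $\kk$, and $\dim A_n=O(n^{d^2})$, where $d$ is the transcendence degree of that field. In particular $\GK A\le d^2+1$.
\end{enumerate}
\end{thmi}

The bound $d^2+1$ is attained for every $d$.

Rogalski and Zhang proved that finiteness of the Gelfand--Kirillov dimension passes from a birationally commutative algebra to any other one with the same graded quotient ring, and left open the comparison of the actual values, see~\cite[Proposition~1.4 and Question~1.5]{RZ}. We compute these values. Let $f$ be the birational map induced by $\sigma$ on a projective model $X$ of the function field. Denote by $v(n)$ the degree, in the Segre embedding of $X^n$, of the closure of the set of orbit segments $(x,f(x),\dots,f^{n-1}(x))$. Following~\cite{CP,LOZ}, we set
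\[
\plov(\sigma)=\limsup_{n\to\infty}\frac{\log v(n)}{\log n}\in[0,+\infty].
\]

\begin{thmi}\label{thm:formula}
Let $A$ be a finitely generated connected graded Ore domain which is birationally PI, and whose function field is finitely generated. Then
\[
\GK A=1+\plov(\sigma).
\]
In particular, $\GK A$ only depends on $\Qgr(A)$.
\end{thmi}

For twisted homogeneous coordinate rings of automorphisms this formula is contained in~\cite{Keeler,LOZ}. There it rests on vanishing theorems on a fixed projective variety, which are not available for a birational map.

The numerical bound in Theorem~\ref{thm:alternative} comes from the next estimate. We write $\lambda_1(f)$ for the first dynamical degree, that is, the exponential growth rate of the degrees of the iterates of $f$.

\begin{thmi}\label{thm:volume}
Let $f$ be a birational self-map of a projective variety of dimension $d$ such that $\lambda_1(f)=1$. Then $v(n)=O(n^{d^2})$.
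\end{thmi}

For automorphisms, the inequality $\plov\le d^2$ was asked for by Lin, Oguiso and Zhang~\cite{LOZ} and proved by Hu and Jiang~\cite{HJ}. For birational maps, Hu~\cite{Hu} recently obtained $v(n)=O(n^{(d^3+2d)/3})$. Theorem~\ref{thm:volume} improves this exponent for all $d\ge3$, and cannot be improved further (Remark~\ref{rem:sharp}).

We also obtain the following extension of Smith's results.

\begin{cori}\label{cor:laurent}
Let $R$ be a commutative $\kk$-algebra which is a domain, and whose fraction field is finitely generated of transcendence degree $d\ge 1$. Let $\sigma$ be a $\kk$-automorphism of $R$. If $\lambda_1(\sigma)>1$, then $(t^m,at^m)$ is a free pair in $R[t;\sigma]$ for some $a\in R$ and $m\ge1$. If $\lambda_1(\sigma)=1$, then $\GK R[t^{\pm1};\sigma]\le d^2+d+1$.
\end{cori}

Let us describe the proofs, and what they borrow from earlier work.
\begin{itemize}
\item The Hodge index theorem enters through a Ptolemy inequality. The resulting estimate (Proposition~\ref{prop:variation}) is a variant of one of Hu's, and the polynomial bound on degrees that follows from it (Theorem~\ref{thm:hu}) is his~\cite{Hu}. We include proofs of both. The new step towards Theorem~\ref{thm:volume} is Proposition~\ref{prop:scale}, in which we compare one pull-back of the polarization with the sum of all its pull-backs over a long time interval.
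\item In the absence of free pairs, every rational function satisfies multilinear recursions with arbitrarily long time steps. These recursions imply both that the function field is finitely generated and that $\lambda_1=1$ (\S\ref{sec:recursion}).
\item The lower bound in Theorem~\ref{thm:formula} combines an interpolation argument on the iterated graph with the linear version of Pl\"unnecke's inequality~\cite{Petridis,Lecouvey} (\S\ref{sec:products}).
\end{itemize}
Our methods do not show that $\GK A$ is an integer. By Theorem~\ref{thm:formula}, this is now purely a question about birational maps.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Nef classes on a function field}

In Sections 1 to 3, $K$ is a finitely generated extension of $\kk$ of transcendence degree $d\ge1$. By a \emph{subspace} of $K$ we mean a finite dimensional $\kk$-vector subspace. The product $UV$ of two subspaces is the span of the products of their elements. A subspace is \emph{generating} if it contains $1$ and generates the field $K$.

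\subsection{Classes attached to subspaces}\label{sec:classes}

A \emph{class} is an element of the inductive limit, under pull-back, of the real N\'eron--Severi spaces of the normal projective models of $K$. These are usually called Cartier $b$-divisor classes. Finitely many classes are always represented on a common model, so that nef classes and the intersection number of $d$ classes are well defined. We write $\alpha\le\beta$ when $\beta-\alpha$ is pseudo-effective on some model. A nef class $\alpha$ is big if $(\alpha^d)>0$. The $\kk$-automorphisms of $K$ act on classes and preserve all these notions.

We need three standard facts, which hold in any characteristic, see~\cite[\S1.4, \S1.6 and Theorem~2.2.15]{Laz}.

\begin{thm}\label{thm:standard}
Let $\alpha_1,\dots,\alpha_d$ be nef classes.
\begin{enumerate}
\item (Monotonicity) If $\alpha\le\beta$, then $(\alpha\cdot\alpha_2\cdots\alpha_d)\le(\beta\cdot\alpha_2\cdots\alpha_d)$.
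\item (Hodge index theorem) If $d\ge2$, the symmetric form $(\alpha,\beta)\mapsto(\alpha\cdot\beta\cdot\alpha_3\cdots\alpha_d)$ is not positive definite on any plane.
\item (Siu's inequality) If $\alpha$ is nef and $\beta$ is big and nef, then
\[
\alpha\le d\,\frac{(\alpha\cdot\beta^{d-1})}{(\beta^d)}\,\beta.
\]
\end{enumerate}
\end{thm}

Monotonicity will be used without further mention.

A non-zero subspace $V$ generates an invertible subsheaf of $K$ on a suitable model. We denote its class by $[V]$. This class is nef, and for $a\in K^*$ and any automorphism $\sigma$ we have
\[
[UV]=[U]+[V],\qquad [aV]=[V],\qquad [\sigma V]=\sigma[V],\qquad [U]\le[V]\ \text{ if } U\subset V.
\]
Suppose that $V$ is generating. It then defines a birational map onto a non-degenerate subvariety of $\mathbb{P}^{\dim V-1}$ of degree $([V]^d)$. The degree of such a variety exceeds its codimension, so that $[V]$ is big and
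\begin{equation}\label{eq:dim-degree}
\dim V\le([V]^d)+d.
\end{equation}
Moreover, for any non-zero subspace $U$ there are $a\in K^*$ and $c\ge1$ with $aU\subset V^c$, whence
\begin{equation}\label{eq:compare}
[U]\le c\,[V].
\end{equation}

\subsection{A consequence of the Hodge index theorem}

Given two big and nef classes $\alpha,\beta$, we set
\[
m_k(\alpha,\beta)=(\alpha^k\cdot\beta^{d-k})>0,
\qquad
\eps_k(\alpha,\beta)=\frac{\sqrt{m_{k-1}(\alpha,\beta)\,m_{k+1}(\alpha,\beta)}}{m_k(\alpha,\beta)},
\]
the second quantity being defined for $0<k<d$. The Hodge index theorem gives $\eps_k\le1$, that is, the sequence $m_k$ is log-concave. When $\eps_k(\alpha,\beta)$ is small, the normalized curve class $\alpha^k\cdot\beta^{d-k-1}$ hardly moves under bounded changes of $\alpha$.

\begin{prop}\label{prop:variation}
Let $0<k<d$ and $\kappa\ge1$. Let $\alpha,\alpha',\beta$ be big and nef classes such that $\kappa^{-1}\alpha\le\alpha'\le\kappa\alpha$, and let $\pi\le\beta$ be a nef class. Then
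\[
\left|
\frac{(\alpha'^k\cdot\pi\cdot\beta^{d-k-1})}{m_k(\alpha',\beta)}
-
\frac{(\alpha^k\cdot\pi\cdot\beta^{d-k-1})}{m_k(\alpha,\beta)}
\right|
\le 2d\,\kappa^{2d}\,\eps_k(\alpha,\beta).
\]
\end{prop}

The proof follows~\cite[\S2]{Hu}. It uses the Ptolemy inequality below, which is attributed there to Hu and Jiang and, in matrix form, to Huang, Huh, Micha{\l}ek, Wang and Wang.

\begin{lem}\label{lem:ptolemy}
Let $(b_{ij})$ be a symmetric $4\times4$ matrix with non-negative entries and at most one positive eigenvalue. Then
\[
\left|\sqrt{b_{13}b_{24}}-\sqrt{b_{14}b_{23}}\right|\le\sqrt{b_{12}b_{34}}.
\]
\end{lem}

\begin{proof}
Replacing the diagonal entries by $0$ subtracts a positive semi-definite matrix, so there is still at most one positive eigenvalue. The new matrix has trace $0$. It is therefore singular or of signature $(1,3)$, and its determinant is at most $0$. If $x,y,z$ denote the three square roots in the statement, this determinant equals
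\[
-(x+y+z)(y+z-x)(z+x-y)(x+y-z).
\]
If one of the last three factors were negative, all the other factors would be positive, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:variation}]
For $s\in[0,1]$, put $\alpha_s=(1-s)\alpha+s\alpha'$, and
\[
\psi(s)=\frac{(\alpha_s^k\cdot\pi\cdot\beta^{d-k-1})}{m_k(\alpha_s,\beta)}.
\]
Fix $s$, and write $m_j=m_j(\alpha_s,\beta)$ and $B(u,w)=(u\cdot w\cdot\alpha_s^{k-1}\cdot\beta^{d-k-1})$. Differentiating, we find
\begin{align*}
\psi'(s)&=\frac{k}{m_k^2}\Bigl(B(\alpha'-\alpha,\pi)B(\alpha_s,\beta)-B(\alpha_s,\pi)B(\alpha'-\alpha,\beta)\Bigr)\\
&=\frac{k}{m_k^2}\,(P-Q),
\end{align*}
with $P=B(\alpha',\pi)B(\alpha,\beta)$ and $Q=B(\alpha,\pi)B(\alpha',\beta)$. By the Hodge index theorem, Lemma~\ref{lem:ptolemy} applies to the Gram matrix of $\alpha,\alpha',\pi,\beta$ for $B$. Since $\alpha,\alpha'\le\kappa\alpha_s$ and $\pi\le\beta$, we get
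\[
|\sqrt P-\sqrt Q|\le\sqrt{B(\alpha,\alpha')B(\pi,\beta)}\le\kappa\sqrt{m_{k+1}m_{k-1}},
\qquad
\sqrt P+\sqrt Q\le2\kappa\, m_k.
\]
Thus $|\psi'(s)|\le2k\kappa^2\eps_k(\alpha_s,\beta)$. Finally $\kappa^{-1}\alpha\le\alpha_s\le\kappa\alpha$ gives $\eps_k(\alpha_s,\beta)\le\kappa^{2k}\eps_k(\alpha,\beta)$, and we conclude by integrating over $[0,1]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Volume growth of birational maps}

This section is devoted to Theorem~\ref{thm:volume}. We fix a $\kk$-automorphism $\sigma$ of $K$ and a generating subspace $V$. Constants may depend on $\sigma$ and $V$, but never on $n$.

\subsection{Degrees and volumes}\label{sec:degrees}

Set $L_i=[\sigma^iV]$ for $i\in\Z$. These classes are big and nef, and their intersection numbers are unchanged when all indices are shifted by the same amount. By~\eqref{eq:compare} there exists $\kappa\ge1$ such that
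\begin{equation}\label{eq:kappa}
\kappa^{-1}L_i\le L_{i+1}\le\kappa L_i\quad\text{for all } i\in\Z.
\end{equation}
We put $V_0=\kk$ and $V_n=V\cdot\sigma V\cdots\sigma^{n-1}V$. The quantities of the introduction are
\[
\lambda_1(\sigma)=\limsup_{n\to\infty}\,(L_n\cdot L_0^{d-1})^{1/n},
\qquad
v(n)=([V_n]^d)=\bigl((L_0+\cdots+L_{n-1})^d\bigr).
\]
The sequence $v(n)$ is non-decreasing. By~\eqref{eq:compare}, changing $V$ modifies these intersection numbers by bounded factors, so that $\lambda_1(\sigma)$ and $\plov(\sigma)$ do not depend on $V$. For fixed $m\ge1$, \eqref{eq:kappa} gives
\[
\sum_{i=0}^{n-1}L_{mi}\le\sum_{i=0}^{mn-1}L_i\le m\kappa^m\sum_{i=0}^{n-1}L_{mi},
\]
hence
\begin{equation}\label{eq:iterate}
\plov(\sigma^m)=\plov(\sigma).
\end{equation}

\subsection{A first polynomial bound}

The following theorem, and its proof by a discrete maximum principle, are due to Hu~\cite{Hu}.

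\begin{thm}[Hu]\label{thm:hu}
If $\lambda_1(\sigma)=1$, then $m_k(L_0,L_n)=O(n^{2k(d-k)})$ for all $0\le k\le d$.
\end{thm}

\begin{proof}
Set $u_k(n)=\log\bigl(m_k(L_0,L_n)/(L_0^d)\bigr)$, so that $u_0=u_d=0$. We first show that there is a constant $C$ such that
\begin{equation}\label{eq:laplace}
|2u_k(n)-u_k(n-1)-u_k(n+1)|\le C\,\eps_k(L_0,L_n)
\end{equation}
for $0<k<d$ and $n\ge1$. Put $\beta_s=(1-s)L_n+sL_{n+1}$. For $\alpha$ big and nef we have
\[
\frac{d}{ds}\log m_k(\alpha,\beta_s)
=(d-k)\,\frac{(\alpha^k\cdot(L_{n+1}-L_n)\cdot\beta_s^{d-k-1})}{m_k(\alpha,\beta_s)}.
\]
Apply Proposition~\ref{prop:variation} to $\beta_s$, with $\pi=\kappa^{-1}L_n$ and with $\pi=\kappa^{-1}L_{n+1}$. Since $\eps_k(L_0,\beta_s)\le\kappa^{2d}\eps_k(L_0,L_n)$, the values of the above derivative at $\alpha=L_0$ and at $\alpha=L_1$ differ by at most $C\eps_k(L_0,L_n)$. Their integrals over $[0,1]$ are $u_k(n+1)-u_k(n)$ and $u_k(n)-u_k(n-1)$, which proves~\eqref{eq:laplace}.

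Choose $T>0$ such that $Ce^{-T}\le1$ and $u_k(1)\le T$ for all $k$. Given $\delta>0$, define
\[
w_k(n)=k(d-k)(2\log n+T)+\delta n .
\]
By log-concavity $u_k(n)\le(d-k)u_{d-1}(n)$, and the right-hand side is $o(n)$ because $\lambda_1(\sigma)=1$. Hence $u_k(n)-w_k(n)$ attains its maximum over $0\le k\le d$ and $n\ge1$. Suppose that this maximum is positive. It is then attained at a point with $0<k<d$ and $n\ge2$. Comparing with the neighbors in the variable $k$, we obtain
\[
2u_k(n)-u_{k-1}(n)-u_{k+1}(n)\ge2(2\log n+T),
\]
that is, $\eps_k(L_0,L_n)\le e^{-T}n^{-2}$. Comparing with the neighbors in the variable $n$, we obtain
\[
2u_k(n)-u_k(n-1)-u_k(n+1)\ge2k(d-k)\log\frac{n^2}{n^2-1}\ge\frac2{n^2}.
\]
These two inequalities contradict~\eqref{eq:laplace}. Thus $u_k\le w_k$, and we let $\delta$ tend to $0$.
\end{proof}

\subsection{Scales of bounded growth}

For $n\ge1$ and $0\le k\le d$ we set
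\[
W_n=\sum_{|j|\le n}L_j,\qquad a_k(n)=m_k(L_0,W_n).
\]
Note that $a_0(n)=v(2n+1)$, whereas $a_d(n)=(L_0^d)$ is constant. The next result is the heart of the proof. It requires no assumption on $\lambda_1(\sigma)$.

\begin{prop}\label{prop:scale}
For every $M\ge1$ there is a constant $C_M$ with the following property. If $a_0(3n)\le M a_0(n)$, then $a_0(n)\le C_M\,n^{d^2}$.
\end{prop}

\begin{proof}
Write $a_k=a_k(n)$, $x_k=a_{k+1}/a_k$ and $\beta=W_{2n}$. We have $(W_{3n}\cdot W_n^{d-1})\le a_0(3n)\le M(W_n^d)$, so that $W_{3n}\le dM\,W_n$ by Siu's inequality. When $|i|\le n$, we have $W_n\le\sigma^{-i}\beta\le W_{3n}$. Setting $R=(dM)^d$, we deduce
\begin{equation}\label{eq:uniform}
a_k\le m_k(L_i,\beta)\le R\,a_k\qquad\text{for } |i|\le n \text{ and } 0\le k\le d.
\end{equation}
In particular $a_0\le(W_n\cdot\beta^{d-1})=\sum_{|i|\le n}m_1(L_i,\beta)\le3nRa_1$, that is,
\begin{equation}\label{eq:x0}
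x_0\ge\frac1{3Rn}.
\end{equation}

Now fix $0<k<d$. We claim that $x_k\ge c\,n^{-2}x_{k-1}$ for some $c>0$ independent of $n$. Put $\eta=R\sqrt{x_k/x_{k-1}}$. By~\eqref{eq:uniform}, we have $\eps_k(L_i,\beta)\le\eta$ for all $|i|\le n$. Consider the linear forms
\[
\psi_i(\pi)=\frac{(L_i^k\cdot\pi\cdot\beta^{d-k-1})}{m_k(L_i,\beta)} .
\]
Summation by parts gives
\begin{align}
\psi_0(W_n)=\sum_{|j|\le n}\psi_j(L_j)
&+\sum_{i=0}^{n-1}(\psi_i-\psi_{i+1})(L_{i+1}+\cdots+L_n)\notag\\
&+\sum_{i=0}^{n-1}(\psi_{-i}-\psi_{-i-1})(L_{-i-1}+\cdots+L_{-n}).\label{eq:abel}
\end{align}
Since $\beta\ge W_n$, the left-hand side is at least $a_k/m_k(L_0,\beta)\ge1/R$.

Let us bound the right-hand side. As $L_j\le\beta$, we have $m_{k+1}(L_j,\beta)\le m_{k-1}(L_j,\beta)$, hence
\[
\psi_j(L_j)=\frac{m_{k+1}(L_j,\beta)}{m_k(L_j,\beta)}\le\eps_k(L_j,\beta)\le\eta.
\]
In the last two sums of~\eqref{eq:abel}, the linear forms are evaluated on nef classes bounded above by $\beta$. By Proposition~\ref{prop:variation} and~\eqref{eq:kappa}, each of these $2n$ terms is at most $2d\kappa^{2d}\eta$. We conclude that
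\[
\frac1R\le(3+4d\kappa^{2d})\,n\,\eta,
\]
which proves the claim.

The claim and~\eqref{eq:x0} yield $x_k\ge c^k(3R)^{-1}n^{-(2k+1)}$ for $0\le k<d$. Since $1+3+\cdots+(2d-1)=d^2$, we obtain
\[
a_0=\frac{(L_0^d)}{x_0x_1\cdots x_{d-1}}\le C_M\,n^{d^2}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}

Apply Theorem~\ref{thm:hu} with $k=d-1$ and with $k=1$. It shows that $(L_{\pm n}\cdot L_0^{d-1})=O(n^{2d-2})$. Siu's inequality then gives $W_n\le Cn^{2d-1}L_0$, so that $a_0(n)=O(n^{2d^2})$.

Set $M=3^{2d^2+1}$ and pick any $n\ge1$. By this polynomial bound, there is a least integer $j\ge0$ such that $a_0(3^{j+1}n)\le Ma_0(3^jn)$. The minimality of $j$ and Proposition~\ref{prop:scale} give
\[
v(n)\le a_0(n)\le M^{-j}a_0(3^jn)\le C_M\,M^{-j}\,3^{jd^2}n^{d^2}\le C_M\,n^{d^2}.
\]
The theorem is proved. \qed

\begin{rem}\label{rem:sharp}
The exponent is attained by the following well-known example, see~\cite{LOZ}. Let $E$ be an elliptic curve, and let $f$ be the automorphism of $E^d$ given by the upper triangular unipotent Jordan block. For $w\in\Z^d$, let $F_w$ be the pull-back of the class of a point by the homomorphism $w\colon E^d\to E$. These classes are nef, and $(F_{w_1}\cdots F_{w_d})=\det(w_1,\dots,w_d)^2$. There is $c>0$ such that $L_i\ge cF_{w(i)}$ for all $i\ge0$, where $w(i)=\bigl(\binom i0,\dots,\binom i{d-1}\bigr)$. Vandermonde's formula gives
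\[
v(n)\ge c'\sum_{0\le i_1,\dots,i_d<n}\ \prod_{p<q}(i_p-i_q)^2\ge c''n^{d^2}
\]
for large $n$. By Theorem~\ref{thm:formula}, the subalgebra of $K[t;\sigma]$ generated by $Vt$ has Gelfand--Kirillov dimension $d^2+1$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The dimension of twisted products}\label{sec:products}

We keep the notation of \S\ref{sec:degrees}. The dimension of a generating subspace can be much smaller than its degree, so that~\eqref{eq:dim-degree} has no converse in general. We show that it has one for the spaces $V_n$, at the level of exponents.

\begin{thm}\label{thm:products}
For any automorphism $\sigma$ and any generating subspace $V$, we have
\[
\limsup_{n\to\infty}\frac{\log\dim V_n}{\log n}=\plov(\sigma).
\]
\end{thm}

\subsection{Interpolation on the iterated graph}

\begin{prop}\label{prop:interpolation}
There is an integer $c\ge1$ such that $\dim\,(V_n)^c\ge v(n)$ for all $n\ge1$.
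\end{prop}

The point is that each coordinate occurs in boundedly many of the equations of the iterated graph. We exploit this by means of the classical Bezoutian determinant.

\begin{proof}
Let $1,y_1,\dots,y_N$ be a basis of $V$, and let $X\subset\Aff^N$ be the variety with coordinate ring $\kk[y_1,\dots,y_N]$. Since $X$ is generically smooth, there are polynomials $g_1,\dots,g_{N-d}$ vanishing on $X$ whose differentials are independent at a general point of $X$. Write $\sigma(y_j)=p_j(y)/q(y)$ with polynomials $p_j,q$ and $q(y)\ne0$.

Consider the space $(\Aff^N)^n$, with blocks of coordinates $z^{(0)},\dots,z^{(n-1)}$. Let $\Gamma$ be its $d$-dimensional subvariety with generic point $z^{(i)}_j=\sigma^i(y_j)$. The $Nn-d$ polynomials
\[
g_l(z^{(0)}),\qquad q(z^{(i)})\,z_j^{(i+1)}-p_j(z^{(i)})\qquad(0\le i<n-1)
\]
vanish on $\Gamma$. Their Jacobian matrix is block triangular, and has maximal rank on a dense open subset $\Gamma^\circ$ of $\Gamma$.

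The space $V_n$ consists of the restrictions to $\Gamma$ of the polynomials of degree at most one in each block. Hence $v(n)$ is the degree of the closure of $\Gamma$ in the Segre embedding of $(\mathbb{P}^N)^n$. By Bertini's theorem, $d$ general polynomials of this type cut $\Gamma^\circ$ transversally in a set $Z$ of $v(n)$ points. Adding them to the previous list, we get polynomials $P_1,\dots,P_{Nn}$ in $Nn$ variables which vanish on $Z$, and whose Jacobian determinant vanishes nowhere on $Z$. Let $\deg_i$ denote the degree in the block $z^{(i)}$. By construction, there is an integer $c$ independent of $n$ and $i$ such that
\[
\sum_l\deg_iP_l\le c .
\]

Number the variables $z_1,\dots,z_{Nn}$. Replacing them one at a time by new variables $w_1,\dots,w_{Nn}$, we can write
\[
P_l(z)-P_l(w)=\sum_j\theta_{lj}(z,w)\,(z_j-w_j),
\]
where the polynomial $\theta_{lj}$ has degree at most $\deg_iP_l$ in the block $z^{(i)}$, and $\theta_{lj}(z,z)=\partial P_l/\partial z_j$. Set $\Delta=\det(\theta_{lj})$. If $\xi\neq\zeta$ are two points of $Z$, the vector $\xi-\zeta$ is in the kernel of the matrix $\theta(\xi,\zeta)$, so that $\Delta(\xi,\zeta)=0$. On the other hand $\Delta(\zeta,\zeta)\ne0$. The restrictions to $\Gamma$ of the polynomials $\Delta(\cdot,\zeta)$, for $\zeta\in Z$, are thus linearly independent. They have degree at most $c$ in each block, hence belong to $(V_n)^c$.
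\end{proof}

\subsection{Pl\"unnecke's inequality}

The linear form of Pl\"unnecke's inequality is due to Lecouvey~\cite{Lecouvey}. We recall the short argument, which goes back to Petridis~\cite{Petridis}.

\begin{lem}\label{lem:plunnecke}
Let $Y$ and $B$ be non-zero subspaces of $K$ with $\dim YB\le\rho\dim Y$. Then $\dim B^c\le\rho^c\dim Y$ for all $c\ge1$.
\end{lem}

\begin{proof}
Choose a non-zero subspace $Y_0\subset Y$ minimizing the ratio $\rho_0=\dim Y_0B/\dim Y_0$, so that $\rho_0\le\rho$. We claim that $\dim SY_0B\le\rho_0\dim SY_0$ for every subspace $S$.

Take a basis $s_1,\dots,s_r$ of $S$, and let $S_j$ be the span of its first $j$ elements. Set $Y_j=\{y\in Y_0: s_jy\in S_{j-1}Y_0\}$ for $1\le j\le r$. Then $s_jY_jB\subset S_{j-1}Y_0B$, and $\dim Y_jB\ge\rho_0\dim Y_j$ by minimality. It follows that
\begin{align*}
\dim S_jY_0B-\dim S_{j-1}Y_0B&\le\dim Y_0B-\dim Y_jB\\
&\le\rho_0(\dim Y_0-\dim Y_j)\\
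&=\rho_0(\dim S_jY_0-\dim S_{j-1}Y_0).
\end{align*}
Summing over $j$ proves the claim. Taking for $S$ the successive powers of $B$, we get $\dim B^c\le\dim B^cY_0\le\rho_0^c\dim Y_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:products}}

Write $b(n)=\dim V_n$, a non-decreasing sequence, and let $\gamma$ be the upper limit in the statement. We have $\gamma\le\plov(\sigma)$ by~\eqref{eq:dim-degree}. For the converse, we may assume that $\gamma$ is finite.

Apply Lemma~\ref{lem:plunnecke} to $B=V_n$ and $Y=\sigma^nV_n$, whose product is $V_{2n}$. Together with Proposition~\ref{prop:interpolation}, this gives
\begin{equation}\label{eq:vb}
v(n)\le\left(\frac{b(2n)}{b(n)}\right)^{c}b(n)\qquad\text{for all } n\ge1.
\end{equation}
Fix $\delta>0$, and for large $n$ put $J=\lceil\delta\log_2n\rceil$. We have
\[
\prod_{j=0}^{J-1}\frac{b(2^{j+1}n)}{b(2^jn)}\le b(2^Jn)\le n^{(1+\delta)\gamma+o(1)} .
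\]
Some factor of this product is therefore at most $\rho:=2^{((1+\delta)\gamma+1)/\delta}$. For the corresponding index $j$, \eqref{eq:vb} yields
\[
v(n)\le v(2^jn)\le\rho^c\,b(2^Jn)\le n^{(1+\delta)\gamma+o(1)}.
\]
Hence $\plov(\sigma)\le(1+\delta)\gamma$ for every $\delta>0$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Graded algebras}

We now prove Theorems~\ref{thm:alternative} and~\ref{thm:formula} and Corollary~\ref{cor:laurent}. From here on, $A\ne\kk$ is a finitely generated connected graded domain which is birationally PI.

\subsection{The graded quotient ring}\label{sec:quotient}

We start with the graded version of an observation of Jategaonkar~\cite{Jat}.

\begin{lem}\label{lem:ore}
If $A$ contains no free pair, then $xA\cap yA\neq0$ and $Ax\cap Ay\neq0$ for all non-zero homogeneous elements $x,y$.
\end{lem}

\begin{proof}
Suppose that $xA\cap yA=0$. Then $x$ and $y$ have positive degrees, so a relation between them has no constant term and reads $xP(x,y)+yQ(x,y)=0$. It forces $P(x,y)=Q(x,y)=0$. By induction on its length, the relation is trivial. Hence $(xy,yx)$ is a free pair. The other side is symmetric.
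\end{proof}

Assume in the rest of \S\ref{sec:quotient} that $A$ satisfies the conclusion of the lemma, as any Ore domain does. Inverting the non-zero homogeneous elements produces a graded division ring $\Qgr(A)$. After dividing all degrees by their greatest common divisor, which affects none of our statements, we can write $\Qgr(A)=D[t^{\pm1};\sigma]$ with $t$ of degree one. The division algebra $D$ embeds in the one appearing in the definition of a birationally PI algebra. It thus satisfies a polynomial identity, and by Kaplansky's theorem it has finite dimension $r$ over its center $K$. We do not assume for the moment that $K$ is finitely generated.

A non-zero element $x\in A_m$ belongs to $D^*t^m$, so that
\begin{equation}\label{eq:commute}
xa=\sigma^m(a)\,x\qquad\text{for all } a\in K.
\end{equation}
Taking a common denominator, we also see that for any subspace $V\subset K$ there is a non-zero homogeneous element $x\in A$ of positive degree such that $Vx\subset A$.

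\begin{lem}\label{lem:upper}
There is a subspace $U\subset K$ containing $1$ such that the spaces $\sigma^iU$, $i\in\Z$, generate the field $K$, and such that
\[
\dim A_n\le r\dim U_n\quad\text{for all } n,\qquad\text{where } U_n=U\cdot\sigma U\cdots\sigma^{n-1}U.
\]
Any larger subspace has the same properties.
\end{lem}

\begin{proof}
Let $e_1=1,e_2,\dots,e_r$ be a basis of $D$ over $K$, and let $E$ be its span over $\kk$. Choose finitely many generators $g_l=b_lt^{n_l}$ of $A$, with $b_l\in D$ and $n_l\ge1$. Let $U$ be any subspace containing $1$ and the coordinates of all the elements $e_ie_j$, $\sigma^{\pm1}(e_j)$ and $b_l\sigma^{n_l}(e_j)$.

Let $K'$ be the field generated by the $\sigma^iU$. Then $D'=\bigoplus_jK'e_j$ is a subring of $D$ of finite dimension over $K'$, hence a division ring. It is stable under $\sigma^{\pm1}$ and contains the $b_l$. The graded division ring $D'[t^{\pm1};\sigma]$ therefore contains $A$, so that $D'=D$ and $K'=K$.

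Since $K$ is central in $D$, we have
\[
g_l\cdot U_nE\,t^n=\sigma^{n_l}(U_n)\,b_l\,\sigma^{n_l}(E)\,t^{n+n_l}
\subset\sigma^{n_l}(U_n)\,UE\,t^{n+n_l}\subset U_{n+n_l}E\,t^{n+n_l}.
\]
By induction $A_n\subset U_nE\,t^n$ for all $n$.
\end{proof}

\subsection{Multilinear recursions}\label{sec:recursion}

Let $\sigma$ be a $\kk$-automorphism of an arbitrary extension $K$ of $\kk$. We say that $a\in K$ is \emph{$m$-dependent} if, for some $s\ge0$, the $2^{s+1}$ products
\begin{equation}\label{eq:monomials}
a^{\epsilon_0}\,\sigma^m(a)^{\epsilon_1}\cdots\sigma^{ms}(a)^{\epsilon_s},\qquad\epsilon_i\in\{0,1\},
\end{equation}
are linearly dependent over $\kk$. If $x$ is a non-zero element of degree $m\ge1$ satisfying~\eqref{eq:commute}, the words of length $s+1$ in $x$ and $ax$ are the products~\eqref{eq:monomials} multiplied by $x^{s+1}$. Consequently,
\begin{equation}\label{eq:criterion}
(x,ax)\text{ is a free pair if and only if } a \text{ is not } m\text{-dependent.}
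\end{equation}

\begin{prop}\label{prop:recursion}
\begin{enumerate}
\item If $a$ is $m$-dependent for some $m\ge1$, then the field $\kk(\sigma^i(a),\,i\in\Z)$ is finitely generated.
\item Suppose that $K=\kk(y_1,\dots,y_N)\ne\kk$, and that each $y_l$ is $m$-dependent for infinitely many $m\ge1$. Then $\lambda_1(\sigma)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a$ be $m$-dependent, and take $s$ minimal in the definition. If $s=0$ then $a\in\kk$, and this case is harmless in what follows. Otherwise write a non-trivial relation as $P+Q\,\sigma^{ms}(a)=0$, where $P$ and $Q$ are multilinear expressions in $a,\dots,\sigma^{m(s-1)}(a)$. The minimality of $s$ implies that $Q\ne0$ in $K$. Applying $\sigma^j$, we see that for all $j\in\Z$ the element $\sigma^{j+ms}(a)$ is a quotient of two elements of the subspace
\[
S_j=\prod_{i=0}^{s-1}\bigl(\kk+\kk\,\sigma^{j+mi}(a)\bigr).
\]
Solving the same relation for $a$, we see likewise that $\sigma^j(a)$ is a quotient of two elements of $S_{j+m}$. The field in (1) is thus generated by the $\sigma^j(a)$ with $0\le j<ms$.

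For (2), let $V$ be the span of $1,y_1,\dots,y_N$, and put $h(b)=([\kk+\kk b]\cdot L_0^{d-1})\ge0$ for $b\in K$. If $b$ is a quotient of two elements of a subspace $S$, then $[\kk+\kk b]\le[S]$. For $a$ as above, this gives
\[
h(\sigma^{j+ms}a)\le\sum_{i=0}^{s-1}h(\sigma^{j+mi}a)\qquad\text{for all } j\in\Z.
\]
An induction along each residue class modulo $m$ shows that $h(\sigma^na)=O(2^{n/m})$. We apply this to $a=y_l$ with $m$ arbitrarily large, and find that $h(\sigma^ny_l)$ grows subexponentially. Finally $V\subset\prod_l(\kk+\kk y_l)$, whence
\[
(L_n\cdot L_0^{d-1})\le\sum_{l=1}^Nh(\sigma^ny_l),
\]
and $\lambda_1(\sigma)=1$.
\end{proof}

\begin{prop}\label{prop:nofree}
If $A$ contains no free pair, then the center $K$ of $D$ is finitely generated over $\kk$, and either $K=\kk$ or $\lambda_1(\sigma)=1$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:ore}, the discussion of \S\ref{sec:quotient} applies. Pick $a\in K$, and a non-zero element $x\in A_m$ with $m\ge1$ and $ax\in A$. For every $j\ge1$, both $x^j$ and $ax^j$ lie in $A$, so that $a$ is $jm$-dependent by~\eqref{eq:criterion}. Lemma~\ref{lem:upper} and Proposition~\ref{prop:recursion}~(1) imply that $K$ is finitely generated. The last assertion follows from Proposition~\ref{prop:recursion}~(2).
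\end{proof}

\subsection{Proof of Theorem~\ref{thm:alternative}}

The two cases exclude each other, since a free pair of degree $m$ gives $\dim A_{mn}\ge2^n$. Suppose that $A$ contains no free pair. By Proposition~\ref{prop:nofree}, the field $K$ is finitely generated. If $K=\kk$, then $\dim A_n$ is bounded by Lemma~\ref{lem:upper}. Otherwise $\lambda_1(\sigma)=1$, and we may take the subspace $U$ of Lemma~\ref{lem:upper} to be generating. Inequality~\eqref{eq:dim-degree} and Theorem~\ref{thm:volume} then give
\begin{equation}\label{eq:final}
\dim A_n\le r\bigl(([U_n]^d)+d\bigr)=O(n^{d^2}).
\end{equation}
Lastly, a domain of polynomial growth is an Ore domain. Indeed, if $xA\cap yA=0$ for two non-zero elements $x,y$, then the $2^n$ words of length $n$ in $x$ and $y$ are linearly independent, and similarly on the other side. \qed

\subsection{Proof of Theorem~\ref{thm:formula}}

If $K=\kk$, then $\dim A_n$ is bounded and both sides are equal to $1$. Assume that $d\ge1$. The first inequality in~\eqref{eq:final} holds without any condition on $\lambda_1(\sigma)$, and shows that $\GK A\le1+\plov(\sigma)$.

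Conversely, let $V$ be a generating subspace of $K$, and choose a non-zero element $x\in A_m$ with $m\ge1$ and $Vx\subset A$. By~\eqref{eq:commute},
\[
A_{mn}\supset(Vx)^n=V\cdot\sigma^mV\cdots\sigma^{m(n-1)}V\cdot x^n.
\]
The dimension $b(n)$ of the right-hand side is non-decreasing in $n$, so that
\[
\sum_{j\le2mn}\dim A_j\ge\sum_{i=n}^{2n}b(i)\ge n\,b(n).
\]
Theorem~\ref{thm:products} applied to $\sigma^m$, and~\eqref{eq:iterate}, give $\GK A\ge1+\plov(\sigma^m)=1+\plov(\sigma)$. \qed

\subsection{Proof of Corollary~\ref{cor:laurent}}

Let $K$ be the fraction field of $R$, and choose $y_1,\dots,y_N\in R$ generating $K$. If $\lambda_1(\sigma)>1$, then by Proposition~\ref{prop:recursion}~(2) some $y_l$ fails to be $m$-dependent for all large $m$. By~\eqref{eq:criterion}, $(t^m,y_lt^m)$ is a free pair.

Suppose that $\lambda_1(\sigma)=1$. Every finitely generated subalgebra of $R[t^{\pm1};\sigma]$ is contained in the algebra generated by $t^{\pm1}$ and some generating subspace $V$ of $K$. Products of at most $n$ of these generators lie in
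\[
\bigoplus_{|j|\le n}\Bigl(\prod_{|i|\le n}\sigma^iV\Bigr)^{n}\,t^j.
\]
By~\eqref{eq:dim-degree}, this space has dimension at most $(2n+1)\bigl(n^dv(2n+1)+d\bigr)$, which is $O(n^{d^2+d+1})$ by Theorem~\ref{thm:volume}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{Smi13b}
\addcontentsline{toc}{section}{References}

\bibitem[AS95]{AS}
M.~Artin and J.~T.~Stafford.
Noncommutative graded domains with quadratic growth.
\emph{Invent. Math.} 122 (1995).

\bibitem[AV90]{AV}
M.~Artin and M.~Van den Bergh.
Twisted homogeneous coordinate rings.
\emph{J. Algebra} 133 (1990).

\bibitem[BG16]{BG}
J.~P.~Bell and B.~Greenfeld.
Free subalgebras of graded algebras.
arXiv:1605.09585.

\bibitem[BR12]{BR}
J.~P.~Bell and D.~Rogalski.
Free subalgebras of quotient rings of Ore extensions.
\emph{Algebra Number Theory} 6 (2012).

\bibitem[CP21]{CP}
S.~Cantat and O.~Paris-Romaskevich.
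Automorphisms of compact K\"ahler manifolds with slow dynamics.
\emph{Trans. Amer. Math. Soc.} 374 (2021).

\bibitem[Hu26]{Hu}
F.~Hu.
Degree growth of rational and meromorphic self-maps.
arXiv:2610.18094.

\bibitem[HJ]{HJ}
F.~Hu and C.~Jiang.
An upper bound for polynomial volume growth of automorphisms of zero entropy.
Preprint, 2024.

\bibitem[Jat69]{Jat}
A.~V.~Jategaonkar.
Ore domains and free algebras.
\emph{Bull. London Math. Soc.} 1 (1969).

\bibitem[Kee00]{Keeler}
D.~S.~Keeler.
Criteria for $\sigma$-ampleness.
\emph{J. Amer. Math. Soc.} 13 (2000).

\bibitem[Laz04]{Laz}
R.~Lazarsfeld.
\emph{Positivity in algebraic geometry I}.
Springer, 2004.

\bibitem[Lec14]{Lecouvey}
C.~Lecouvey.
Pl\"unnecke and Kneser type theorems for dimension estimates.
\emph{Combinatorica} 34 (2014).

\bibitem[LOZ25]{LOZ}
H.-Y.~Lin, K.~Oguiso and D.-Q.~Zhang.
Polynomial log-volume growth and the GK-dimensions of twisted homogeneous coordinate rings.
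\emph{J. Noncommut. Geom.} (2025).

\bibitem[Pet12]{Petridis}
G.~Petridis.
New proofs of Pl\"unnecke-type estimates for product sets in groups.
\emph{Combinatorica} 32 (2012).

\bibitem[Rog09]{Rogalski}
D.~Rogalski.
GK-dimension of birationally commutative surfaces.
\emph{Trans. Amer. Math. Soc.} 361 (2009).

\bibitem[RZ08]{RZ}
D.~Rogalski and J.~J.~Zhang.
Canonical maps to twisted rings.
\emph{Math. Z.} 259 (2008).

\bibitem[Smi76]{MSmith}
M.~K.~Smith.
Universal enveloping algebras with subexponential but not polynomially bounded growth.
\emph{Proc. Amer. Math. Soc.} 60 (1976).

\bibitem[Smi13a]{Smith1}
S.~P.~Smith.
Free algebras arising from positive-entropy automorphisms of surfaces.
Preprint, 2013.

\bibitem[Smi13b]{Smith2}
S.~P.~Smith.
Free subalgebras of the skew polynomial rings $k[x,y][t;\sigma]$ and $k[x,x^{-1},y,y^{-1}][t;\sigma]$.
arXiv:1308.1694.

\end{thebibliography}

\end{document}
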